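\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\title[Rapid Decay, Higman Embeddings, and Expanders]{Rapid Decay, Higman Embeddings, and Isocohomological Groups Containing Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65; Secondary 20F10, 20F06, 58B34}
\keywords{property RD, polynomial cohomology, higher Dehn functions, Higman embedding, expanders, Novikov conjecture}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cC}{{\mathcal{C}}}

\begin{document}

\begin{abstract}
A group with a finite classifying space satisfies the strong Novikov conjecture if it is isocohomological and has property RD, and also if it embeds coarsely in Hilbert space. Ji and Ramsey left open whether one of these classes contains the other. We show that neither does. We construct a group with a finite classifying space, property RD, and polynomially bounded homological Dehn functions in every dimension, which coarsely contains expanders. It can be taken to be the fundamental group of a closed aspherical manifold. The construction rests on a new form of Higman's embedding theorem. In particular, a finitely generated group embeds in a finitely presented group with property RD if and only if it is recursively presented and has property RD.
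\end{abstract}

\maketitle

\section{Introduction}

The Novikov conjecture asserts that the higher signatures of a closed oriented manifold with fundamental group $G$ are homotopy invariants. It follows from the strong Novikov conjecture, which says that the assembly map $K_*(BG)\to K_*(C^*_r(G))$ is rationally injective. Two general criteria for the latter have been much used. One, due to Yu \cite{Yu} and Skandalis--Tu--Yu \cite{STY}, is that $G$ embeds coarsely in Hilbert space. The other, due to Connes and Moscovici \cite{CM}, consists of two conditions.

(1) $G$ has Jolissaint's property RD \cite{Jo}.

(2) Every class in $H^*(G;\C)$ is represented by a cocycle of polynomial growth.

A finitely generated group is \emph{isocohomological} if its polynomial cohomology agrees with its ordinary cohomology for all coefficients. This implies (2). Meyer \cite{Me} and Ogle \cite{Og} established it for polynomially combable groups. Ji and Ramsey \cite{JR} related it to polynomial bounds on the higher Dehn functions, and studied the class of isocohomological groups with property RD and a classifying space of finite type. Their paper ends by leaving open whether this class contains, or is contained in, the class of coarsely embeddable groups. Half of this is easy, since an amenable group of exponential growth embeds coarsely and fails RD. The other half asks whether this geometric form of the Connes--Moscovici criterion reaches any group that coarse embeddings do not. Engel \cite[\S1.2]{En} lists related questions.

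Groups that contain expanders, and so do not embed coarsely in Hilbert space, were constructed by Gromov \cite{Gro} and Osajda \cite{Os}. Sapir \cite{Sa1} obtained examples with finite classifying spaces from a version of Higman's embedding theorem \cite{Hi} that preserves asphericity. His theorem makes no assertion about property RD or Dehn functions. Alekseev and Finn-Sell \cite{AF} recently found groups with property RD that contain expanders, but their groups are not finitely presented. What is missing is an embedding theorem that controls the analysis and the fillings together. The universal group of type $F_\infty$ in \cite{OAI} cannot serve, because property RD passes to subgroups.

In this paper we prove such a theorem (Theorem \ref{embed}). Every finitely generated, recursively presented group $M$ embeds in a finitely presented group $G$ which has property RD whenever $M$ does. If the presentation of $M$ is aspherical, then $G$ has a finite classifying space. If the presentation also satisfies a polynomial isoperimetric inequality, then all Dehn functions of $G$ are polynomially bounded, however long it takes to enumerate the relators. The first assertion determines the finitely generated subgroups of finitely presented groups with property RD (Corollary \ref{higman}). The three together give an isocohomological group with property RD and a finite classifying space that contains expanders (Theorem \ref{main}), which settles the question above. As far as we know, no finitely presented group with property RD was previously known to fail to embed coarsely in Hilbert space. As in \cite{JR}, our Dehn functions measure fillings by integral chains.

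In section 2 we formulate rapid decay and polynomial filling for weighted complexes, and show that both pass through suitable trees of spaces. The arguments are in the spirit of \cite{RRS,Sa2,CG} for rapid decay and of \cite{SW} for fillings. Section 3 contains the main construction. It is modelled on Davis's reflection trick \cite{Da}, with the reflections replaced by infinite groups that move their own mirrors. It turns an infinite complex whose cells come in finitely many affine families into a cocompact one.

In section 4 we encode a recursive presentation in such a complex. We use Minsky's machines \cite{Mi}, much as Aanderaa and Cohen \cite{AC} used modular machines. The machine does not attach relators. It cones off acyclic complexes, so homology cannot see how long it runs. The use of acyclic complexes to separate homology from homotopy goes back to \cite{BB,Le}.

In the final section we supply the group $M$. That graphical small cancellation groups with small overlaps can have property RD is due to Alekseev and Finn-Sell \cite{AF}, following Arzhantseva and Dru\c{t}u \cite{AD} in the classical case. We need a recursive presentation, so we include a complete proof of the version used.

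\section{Rapid decay and fillings in trees of spaces}

Throughout, $C$ denotes a constant and $P$ an increasing polynomial. Both may change from line to line. Chains are cellular with integer coefficients, and $|c|_1$ is the $\ell^1$ norm.

A group is of \emph{type $F$} if it has a finite classifying space. Its $n$-th Dehn function $d^n(k)$ is the least number such that every $n$-cycle $z$ in the universal cover with $|z|_1\le k$ bounds a chain $c$ with $|c|_1\le d^n(k)$. Whether these functions are polynomially bounded does not depend on the finite classifying space. If they all are, then the group is isocohomological. This is the implication (3)$\Rightarrow$(1) of \cite[Theorem 2.6]{JR}.

A group has \emph{property RD} with respect to a length function if $\|f*g\|_2\le P(n)\|f\|_2\|g\|_2$ whenever $f$ is supported in the ball of radius $n$. When no length is named, word length is meant. The property passes to finitely generated subgroups \cite{Jo} and holds for hyperbolic groups \cite{Ha}. We also use Garncarek's theorem \cite[Theorem 4.1]{Ga}: if $G$ is finitely generated, $G/N$ has RD, and $N$ has RD with respect to the restriction of the word length of $G$, then $G$ has RD.

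Let $\Gamma$ act freely on a set $E$. For an invariant function $f:E^2\to[0,\infty)$ put $\|f\|^2=\sum_{\Gamma\backslash E^2}f^2$. For an invariant set $\cS\subset E^3$, let $\|\cS\|$ be the least constant such that
\[
\sum_{(x,y,z)\in\Gamma\backslash\cS}f(x,y)g(y,z)h(z,x)\le\|\cS\|\,\|f\|\,\|g\|\,\|h\|
\]
for all such $f,g,h$. This quantity is monotone and subadditive in $\cS$. If $\Gamma$ is trivial then $\|\cS\|\le1$, since the trace of a product of three matrices is at most the product of their Hilbert--Schmidt norms.

Property RD is equivalent to a polynomial bound on the norm of the set of triples in $\Gamma$ of diameter at most $n$. Indeed, such a bound gives $\|f*f\|_2\le P(2n)\|f\|_2^2$ for $f$ supported in the $n$-ball. Iterating this for self-adjoint $f$ bounds the operator norm $\lim_k\|f^{*2^k}\|_2^{1/2^k}$ by $\|f\|_2\prod_{j\ge1}P(2^jn)^{1/2^j}$. The converse is immediate.

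\begin{lem}\label{centre}
Let $\Gamma$ act freely on $E$ and $E'$, and let $\cS\subset E^3$ and $\cS'\subset (E')^3$ be invariant. Suppose that sets $\kappa(x,y)\subset E'$ with at most $m$ elements are assigned equivariantly to the pairs in $E$. Suppose that for each $(x,y,z)\in\cS$ there is $(a,b,c)\in\cS'$ with
\[
a,b\in \kappa(x,y),\qquad b,c\in \kappa(y,z),\qquad c,a\in \kappa(z,x).
\]
Then $\|\cS\|\le m^3\|\cS'\|$. In particular, $\|\cS\|\le8\|\cS'\|$ if some equivariant map $E\to E'$ carries $\cS$ into $\cS'$.
\end{lem}

\begin{proof}
Let $f'(a,b)^2$ be the sum of $f(x,y)^2$ over the pairs with $a,b\in \kappa(x,y)$. Then $\|f'\|\le m\|f\|$. Define $g'$ and $h'$ in the same way. For fixed $(a,b,c)$, the trace inequality bounds the sum of $f(x,y)g(y,z)h(z,x)$ over all triples satisfying the displayed conditions by $f'(a,b)g'(b,c)h'(c,a)$. Now sum over $\Gamma\backslash\cS'$.
\end{proof}

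A \emph{weighted complex} is a finite-dimensional CW complex with a weight $|y|\ge1$ on each cell $y$. We require that $|\partial y|_1\le C$ and that $y$ lies in a subcomplex with at most $C$ cells, each of weight at most $C|y|$. The \emph{size} of a finite subcomplex is the sum of the weights of its cells. We say that a set of cells \emph{has size at most $n$} if it lies in a \emph{connected} subcomplex of size at most $n$. A chain $c$ has size at most $n$ if its support does and $|c|_1\le n$.

\begin{defn}
Let $\Gamma$ act freely on a connected weighted complex $Z$, preserving weights. We consider two properties.
\begin{enumerate}
\item[(R)] The set of triples of vertices of size at most $n$ has norm at most $P(n)$.
\item[(F)] Every reduced cycle of size at most $n$ bounds a chain of size at most $P(n)$.
\end{enumerate}
\end{defn}

In degree zero (F) is automatic. A family has either property \emph{uniformly} if one polynomial serves for all its members. For a possibly disconnected weighted complex $Y$, we say that $\widetilde Y$ satisfies (R) or (F) if the universal covers of the components of $Y$, with their deck groups, do so uniformly.

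Neither property changes if cells are subdivided according to finitely many patterns, each new cell taking the weight of the old cell that contains its interior. For (R) this follows from Lemma \ref{centre}. For (F) use the usual cell-by-cell chain homotopy equivalence.

Suppose that $Z$ is contractible and cocompact, with all weights $1$. Then (R) is equivalent to property RD for $\Gamma$, and (F) is equivalent to polynomial bounds on all the Dehn functions. For the second equivalence, split a cycle into connected components, and note that every component of a minimal filling meets the cycle.

A \emph{splitting} of $Z$ consists of a $\Gamma$-tree $T$ and an equivariant family of connected subcomplexes $Z_s$, indexed by the vertices of $T$. We require that the vertices $s$ for which $Z_s$ contains a given cell span a nonempty subtree, and that $Z_e=Z_s\cap Z_{s'}$ is nonempty and connected for each edge $e=ss'$. The $Z_s$ and $Z_e$ are the \emph{pieces}. A piece may carry weights of its own, chosen equivariantly and no smaller than those of $Z$.

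We fix an equivariant map $t$ from cells to vertices of $T$ with $y\subset Z_{t(y)}$. For a connected subcomplex $D$, let $T_D$ be the subtree spanned by $t(D)$. A cell lying in pieces on both sides of an edge $e$ lies in $Z_e$. Hence $D$ meets every piece indexed by $T_D$.

\begin{defn}
The splitting is \emph{polynomial} if the following holds for every connected subcomplex $D$ of size at most $n$. The tree $T_D$ has at most $P(n)$ vertices, and for every vertex or edge $s$ of $T_D$, the set $D\cap Z_s$ has size at most $P(n)$ in $Z_s$.
\end{defn}

\begin{lem}\label{split}
Let $Z$ have a polynomial splitting. If the vertex pieces, with the actions of their stabilizers, satisfy {\rm(R)} uniformly, then $Z$ satisfies {\rm(R)}. If all pieces satisfy {\rm(F)} uniformly, then $Z$ satisfies {\rm(F)}. The resulting bounds depend only on the given ones.
\end{lem}

\begin{proof}
Let $E'$ be the disjoint union of the vertex sets of the vertex pieces. For a vertex $x$ of $Z$ and a vertex $s$ of $T$, choose a vertex $a(x,s)$ of $Z_s$ for which $\{x,a(x,s)\}$ has least size. The choice can be made equivariantly because $\Gamma$ acts freely. If $\{x,y\}$ has size at most $n$, let $\kappa(x,y)\subset E'$ consist of the $a(x,s)$ and $a(y,s)$ with $s\in[t(x),t(y)]$. Otherwise let it be empty. It has at most $2P(n)$ elements.

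Let $x,y,z$ lie in a connected subcomplex $D$ of size at most $n$, and let $s$ be the median of $t(x),t(y),t(z)$. Since $D$ meets $Z_s$, some connected subcomplex of size at most $4n$ contains $D$ together with $a(x,s),a(y,s),a(z,s)$. These three vertices therefore form a set of size at most $P(4n)$ in $Z_s$. The set of all such triples in $E'$ is a disjoint union over $s$. Its norm is at most the supremum of the norms for the separate pieces. Now (R) follows from Lemma \ref{centre}.

For (F), let $z$ be a cycle of positive degree in $D$ with $|z|_1\le n$. Write $z=\sum z_s$, grouping the cells by the value of $t$, and choose a root of $T_D$. For an edge $e$ of $T_D$, let $z^e$ be the sum of the $z_s$ beyond $e$. The reduced cycle $\partial z^e=-\partial(z-z^e)$ is supported on both sides of $e$, hence in $D\cap Z_e$. So it bounds a chain $c_e$ of polynomial size in $Z_e$.

Enlarge $D$ to a connected subcomplex $D^+$ of polynomial size that carries all the $c_e$. For a vertex $s$ of $T_D$ let $e(s)$ be the edge towards the root. Then
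\[
z_s-c_{e(s)}+\sum_{e\ni s,\ e\ne e(s)}c_e
\]
is a cycle in $D^+\cap Z_s$, where the middle term is absent at the root. It has polynomial size in $Z_s$, so it has a filling there of polynomial size. These cycles add up to $z$, and there are at most $P(n)$ of them.
\end{proof}

Let $\cC$ be the class of groups of type $F$ that have property RD and polynomially bounded Dehn functions in every dimension.

\begin{cor}\label{graphs}
The fundamental group of a finite graph of groups is in $\cC$ if all vertex and edge groups are in $\cC$ and are undistorted in it. In particular, if $H\in\cC$ and $\Lambda$ is a finite direct product of finitely generated free groups, then $H\times\Lambda\in\cC$.
\end{cor}

\begin{proof}
Form a graph of finite classifying spaces and cut each cylinder in the middle. This splits the universal cover into contractible pieces, each cocompact under its stabilizer. Incident cells have equal or adjacent values of $t$, and the pieces are undistorted. So the splitting is polynomial and Lemma \ref{split} applies. The product of $H$ with a free group is a multiple HNN extension of the retract $H$.
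\end{proof}

\section{A reflection trick for affine complexes}

An \emph{index group} is a finite direct product of finitely generated free groups, with its word length. The trivial group and $\Z^k$ are examples. A map between index groups is \emph{affine} if it has the form $u\mapsto\varphi(u)c$, where $c$ is a constant and $\varphi$ is a homomorphism, its \emph{linear part}.

\begin{defn}
An \emph{affine complex} is a $\Delta$-complex $X$ with a map of $\Delta$-complexes onto a finite $\Delta$-complex $\Sigma$. The simplices over $\sigma\in\Sigma$ are said to have \emph{type} $\sigma$. They are indexed by an index group $\Lambda_\sigma$, and every face operator is an affine map. The simplex indexed by $u$ has \emph{name} $u$ and weight $1+|u|$.
\end{defn}

No symmetry of $X$ is assumed, and $X$ need not be connected or locally finite.

\begin{thm}\label{reflect}
Let $X_0$ be a component of an affine complex $X$. Then $\pi_1(X_0)$ embeds in a finitely presented group $G$ with the following properties.
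\begin{enumerate}
\item[(1)] If $\widetilde X$ satisfies {\rm(R)}, then $G$ has property RD.
\item[(2)] If every component of $X$ is aspherical, then $G$ is of type $F$.
\item[(3)] If $\widetilde X$ satisfies {\rm(F)}, then $G$ is of type $F$ and all its Dehn functions are polynomially bounded.
\end{enumerate}
\end{thm}

We begin with a normalization. The barycentric subdivision of $X$ is affine, each new simplex taking the name of the old simplex that contains its interior. After two subdivisions, $\Sigma$ is the order complex of a finite poset. A simplex of $X$ is then determined by its type and its highest vertex, and it has the same name as that vertex. We assume this from now on, and we order the types by inclusion.

For $\rho\subset\sigma$ let $f_{\rho\sigma}:\Lambda_\sigma\to\Lambda_\rho$ be the face map and $\varphi_{\rho\sigma}$ its linear part. The \emph{mirror} $X_\tau$ is the subcomplex of simplices whose types are contained in $\tau$. The simplex of type $\sigma\subset\tau$ and name $u$ is a face of the simplex of type $\sigma\cup\{\min\tau\}$ and name $u$. Hence \emph{each component of $X_\tau$ is a cone, and coning a simplex does not change its name.} The apex is the unique vertex of type $\min\tau$ in the component.

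Let $U$ be an upward closed set of types. Let $W_U$ be the quotient of the free product of the $\Lambda_\sigma$, $\sigma\in U$, by the relations
\[
\lambda\mu\lambda^{-1}=\varphi_{\rho\sigma}(\lambda)\,\mu\,\varphi_{\rho\sigma}(\lambda)^{-1}
\qquad(\rho\subsetneq\sigma\text{ in }U,\ \lambda\in\Lambda_\sigma,\ \mu\in\Lambda_\rho).
\]
If $V\subset U$ is also upward closed, then killing the $\Lambda_\sigma$ with $\sigma\notin V$ retracts $W_U$ onto $W_V$ without increasing word length. For any type $\rho$ put $U(\rho)=\{\sigma\in U:\sigma\supset\rho\}$. The maps $\varphi_{\rho\sigma}$ respect the relations, so they define a homomorphism
\[
\Phi_\rho:W_{U(\rho)}\to\Lambda_\rho.
\]

Let $\tau$ be minimal in $U$. Put $U'=U\setminus\{\tau\}$, $W'=W_{U'}$, $B=W_{U(\tau)}$ and $B'=W_{U'(\tau)}$. The presentations give
\begin{equation}\label{amalgam}
W_U=W'*_{B'}B,\qquad B=\Lambda_\tau\rtimes B'=\Lambda_\tau\times\ker\Phi_\tau,\qquad\ker\Phi_\tau\cong B'.
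\end{equation}
The direct product arises because $B'$ acts on $\Lambda_\tau$ by inner automorphisms, through $\Phi_\tau$. The groups $W'$, $B$ and $B'$ are retracts of $W_U$. By Corollary \ref{graphs} and induction, \emph{every $W_U$ is in $\cC$.}

Define a complex $Y_U$ over $\Sigma$ as follows. Its simplices of type $\rho$ are the classes $[g,u]$ of pairs in $W_U\times\Lambda_\rho$ under
\[
[gk,u]=[g,\Phi_\rho(k)u]\qquad(k\in W_{U(\rho)}).
\]
The face of type $\rho'\subset\rho$ is $[g,f_{\rho'\rho}(u)]$. This is well defined because $f_{\rho'\rho}(\lambda u)=\varphi_{\rho'\rho}(\lambda)f_{\rho'\rho}(u)$. The weight $|y|_U$ is the minimum of $1+|g|+|u|$ over the representatives of $y$. The group $W_U$ acts on $Y_U$, with $|gy|_U\le|g|+|y|_U$. Note that $Y_\emptyset=X$.

\begin{lem}\label{step}
The map $Y_{U'}\to Y_U$ is injective, and $\pi_1$-injective on each component. If all components of $Y_{U'}$ are aspherical, so are those of $Y_U$. If $\widetilde Y_{U'}$ satisfies {\rm(R)} or {\rm(F)}, so does $\widetilde Y_U$.
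\end{lem}

\begin{proof}
Write $Y'=Y_{U'}$. By induction $X\subset Y'$. The group $B$ acts on $X_\tau$ through the maps $\Phi_\rho$, $\rho\subset\tau$, and the inclusion $X_\tau\subset Y'$ is $B'$-equivariant. So we can form a diagram of complexes over the Bass--Serre tree of \eqref{amalgam}. Place a copy $gY'$ at the vertex $gW'$, and a copy $gX_\tau$ at the vertex $gB$ and at the edge $gB'$.

The colimit of this diagram is $Y_U$. Indeed, if $\rho\not\subset\tau$ then $U(\rho)=U'(\rho)$, and no simplices of type $\rho$ are identified. If $\rho\subset\tau$ then $W_{U(\rho)}$ is generated by $W_{U'(\rho)}$ and $B$, so the identifications are exactly those that define $Y_U$.

The diagram consists of injections over a tree. Therefore each of its spaces embeds in $Y_U$, and the spaces containing a given simplex form a subtree. It follows that $Y_U$ is homotopy equivalent to the union of the mapping cylinders of the diagram. Passing to components makes this union a graph of spaces with contractible edge spaces. This proves the first two assertions. It also gives a splitting of the universal cover $Z$ of any component of $Y_U$, whose pieces are the components of the preimages of the spaces in the diagram. Each piece is a cone or the universal cover of a component of some $gY'$, and all edge pieces are cones.

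We next show that
\begin{equation}\label{undist}
|y|_{U'}\le C|y|_U\qquad(y\in Y').
\end{equation}
Let $y=[h,u]$ have type $\rho$, and let $r:W_U\to W'$ be the retraction. Since $y\in Y'$, we have $h=h'k$ with $h'\in W'$ and $k\in W_{U(\rho)}$. The element $k'=r(h)^{-1}h=r(k)^{-1}k$ lies in $W_{U(\rho)}$ and has length at most $2|h|$. Now $y=[r(h),\Phi_\rho(k')u]$, which gives \eqref{undist}. By iteration, $|y|_\emptyset\le C|y|_U$ for $y\in X$.

Choose a shortest representative $g$ of each coset in the Bass--Serre tree. In a piece over $gY'$, give a simplex over $gy$ the weight $|g|+|y|_{U'}$. In a piece over $gX_\tau$, give it the weight $|g|+|y|_\emptyset$. These weights are no smaller than those of $Z$. By \eqref{undist}, a simplex of weight $w$ in $Z$ has weight at most $C(|g|+w)$ in the piece.

Adding $|g|$ to all weights preserves (R). It also preserves (F) uniformly, since a nonzero cycle of size at most $n$ can exist only if $|g|\le n$. The cones have trivial stabilizers, so they satisfy (R). They satisfy (F) uniformly because coning preserves names.

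It remains to show that the splitting is polynomial. For each simplex of $Y_U$ fix a representative $[g,u]$ that realizes its weight. For a lift $y$ of this simplex, let $t(y)$ be the piece over $gY'$ that contains $y$.

Let $D\subset Z$ be connected, of size at most $n$. Suppose that $y'$ is a face of $y$ in $D$, and let $g',g$ be the chosen group elements. Both have length at most $n$. All pieces between $t(y)$ and $t(y')$ contain $y'$, so they correspond bijectively to the geodesic from $gW'$ to $g'W'$ in the Bass--Serre tree. That geodesic is covered by the paths traced from $W'$ by shortest words for $g$ and $g'$. Thus it has length at most $4n$, and each of its cosets has a representative of length at most $n$. Consequently $T_D$ has at most $Cn^2$ vertices. Moreover, in every piece indexed by $T_D$, the simplices of $D$ have weight at most $Cn$.

If $Z_s$ is a cone, joining the vertices of $D\cap Z_s$ to the apex shows that $D\cap Z_s$ has polynomial size. Suppose $Z_s$ is not a cone. An edge path in $D$ that leaves $Z_s$ and returns does so through a single edge piece $Z_e$, with $e$ in $T_D$. Replace this excursion by at most two edges through the apex of $Z_e$. These edges have weight at most $Cn$ in $Z_e$, hence in $Z$, hence (with a larger constant) in $Z_s$. So again $D\cap Z_s$ has polynomial size in $Z_s$. No constant depends on the component $Z$, and Lemma \ref{split} completes the proof.
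\end{proof}

\begin{proof}[Proof of Theorem \ref{reflect}]
Let $W$ and $Y$ correspond to the set of all types. Let $Y_0$ be the component of $Y$ containing $X_0$, let $Z$ be its universal cover, and put $N=\pi_1(Y_0)$. By Lemma \ref{step}, $\pi_1(X_0)$ embeds in $N$, and $Z$ is contractible, or satisfies (R) or (F), under the corresponding hypothesis on $X$.

Let $G$ be the group of pairs consisting of an element of $W$ that preserves $Y_0$ and a lift of its action to $Z$. There is an exact sequence
\[
1\to N\to G\to W.
\]
In $Y$ we have $[g,u]=gu[1,1]$. Thus $W$ is transitive on the simplices of each type $\rho$, and the stabilizer of $[1,1]$ is $\ker\Phi_\rho$. By \eqref{amalgam} this stabilizer is a retract of $W$ and belongs to $\cC$. It follows that $G$ has one orbit of simplices of each type occurring in $Z$. Each stabilizer $G_y$ fixes $y$ pointwise and maps isomorphically onto a conjugate of some $\ker\Phi_\rho$.

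Apply the Borel construction and replace its fibres by finite classifying spaces of the stabilizers \cite[\S6.1]{Ge}. This gives a free cocompact $G$-complex $E$, homotopy equivalent to $Z$, and an equivariant cellular map $E\to Z$. The part of $E$ over an open simplex $y$ is $E_y\times y$, where $E_y$ is a contractible cocompact $G_y$-complex. Hence $G$ is finitely presented, and (2) holds. The stabilizers are undistorted in $G$, because their images are undistorted in $W$.

Fix a vertex $x$ of $Z$ and orbit representatives $y_\rho$. For a simplex $y$ of type $\rho$ put $\|y\|=\min\{|g|:gy_\rho=y\}$. We claim that \emph{$\|y\|$ and the size of $\{x,y\}$ are polynomially bounded in terms of each other.}

Suppose $\|y\|\le n$. Following a word of length $n$ joins $x$ to $y$ by $O(n)$ simplices. They are translates of finitely many fixed simplices by elements of length at most $n$, so each has weight $O(n)$.

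Conversely, for each $y$ choose $g_y\in G$ with $g_yy_\rho=y$ whose image in $W$ has length at most $|y|+C$. Let $y'$ be a face of $y$, of type $\rho'$. There is an element $h$, depending only on $\rho$ and $\rho'$, such that $g_{y'}^{-1}g_yh$ fixes $y_{\rho'}$. The image of this product in $W$ has length at most $C(|y|+|y'|)$. The stabilizer of $y_{\rho'}$ embeds in $W$ without distortion, so a bound of the same form holds in $G$. Summing along a chain of incident simplices from $x$ to $y$ proves the claim.

Assume (R). By the claim and Lemma \ref{centre}, applied to the orbit map $N\to Nx$, the group $N$ has RD with respect to the word length of $G$. The quotient $G/N$ is a finitely generated subgroup of $W$, so it has RD. Garncarek's theorem gives (1).

Assume (F). Then $Z$ is acyclic, hence contractible, and so is $E$. We verify (F) for $E$ with unit weights. Let $z$ be a cycle of positive degree and size at most $n$, translated to lie near a base vertex. Call a chain in $E$ \emph{small} if its norm, and the distances of its cells from the base vertex, are polynomially bounded in $n$. We need a small filling of $z$.

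Let $p:C_*(E)\to C_*(Z)$ be the induced chain map. It sends $v\times y$ to $y$ when $v$ is a vertex of $E_y$, and it kills all other cells. By the claim, $p(z)$ has polynomial size, so it bounds a chain $c$ of polynomial size. By the claim again, $c=p(\hat c)$ for a small chain $\hat c$. Then $z_1=z-\partial\hat c$ is a small cycle with $p(z_1)=0$.

Let $k$ be the largest dimension of a simplex of $Z$ over which $z_1$ has a term. Over a $k$-simplex $y$, the part of $z_1$ has the form $z_y\times y$, where $z_y$ is a cycle in $E_y$. It is a reduced cycle because $p(z_1)=0$. The stabilizers are undistorted and belong to $\cC$, so $z_y=\partial c_y$ with $c_y\times y$ small. Subtracting $\partial\sum_y c_y\times y$ from $z_1$ lowers $k$ and leaves a small cycle in $\ker p$. After at most $\dim Z+1$ such steps nothing remains. This proves (3).
\end{proof}

\section{Classifying spaces for recursively presented groups}

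Let $A$ be a finite set, $F$ the free group on $A$, and $R\subset F$ a recursively enumerable set. Put $M=\langle A\mid R\rangle$. The presentation is \emph{aspherical} if its $2$-complex is. It satisfies a \emph{polynomial isoperimetric inequality} if every word of length $n$ that is trivial in $M$ bounds a van Kampen diagram whose faces have total perimeter at most $P(n)$.

\begin{thm}\label{embed}
The group $M$ embeds in a finitely presented group $G$ with the following properties.
\begin{enumerate}
\item[(1)] If $M$ has property RD, so does $G$.
\item[(2)] If the presentation is aspherical, then $G$ is of type $F$.
\item[(3)] If the presentation is aspherical and satisfies a polynomial isoperimetric inequality, then all Dehn functions of $G$ are polynomially bounded, and $G$ is isocohomological.
\end{enumerate}
\end{thm}

Part (2) by itself is due to Sapir \cite{Sa1}, who obtains a $2$-dimensional classifying space. We prove the theorem by constructing an affine complex to which Theorem \ref{reflect} applies. Two ingredients are needed.

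\begin{lem}\label{forest}
There is an affine complex $\Omega$ which is a forest, with a family of vertices $\iota(u)$ named by $u\in F$, and a set of \emph{terminal} vertices parametrized by an injective affine map, such that the following hold.
\begin{enumerate}
\item[(1)] Each component contains at most one $\iota(u)$ and at most one terminal vertex.
\item[(2)] The component $\Omega_u$ of $\iota(u)$ contains a terminal vertex if and only if $u\in R$.
\item[(3)] Every cell of $\Omega_u$ has weight at least $1+|u|$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an injective partial recursive function $n\mapsto r_n$ with image $R$. Consider deterministic machines with finitely many states and counters. An instruction increments a counter, or tests a counter and decrements it if it is positive, or prints a letter of $A^{\pm1}$. Counter machines compute all partial recursive functions \cite{Mi}. So there is such a machine with the following behaviour. Started in state $q_0$ with counters $(n,0,\dots,0)$, where $r_n$ is defined, it prints $r_n$ and halts in state $q_f$ with all counters zero. On any other starting contents it runs forever.

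Encode the counters as $N=\prod p_i^{c_i}$, where the $p_i$ are distinct primes and $p_1=2$. Incrementing is multiplication by $p_i$, and testing is a test of divisibility by $p_i$. These rules make sense for every $N\in\Z$.

Form a directed graph with vertices $(q;u,m,w,N,t)$, where $q$ is a state, $u,w\in F$ and $m,N,t\in\Z$. For $q\ne q_f$ there is one outgoing edge. It changes $q$ and $N$ according to the instruction, multiplies $w$ on the right by the letter printed, if any, and increases $t$ by one. It leaves $u$ and $m$ fixed. Sorting the edges by $q$ and by the residue of $N$ modulo the relevant prime makes this graph affine.

Each vertex has at most one outgoing edge, and $t$ increases along edges. So the graph is a forest, and each component has at most one vertex in state $q_f$. Declare the vertices $(q_f;u,m,u,1,t)$ terminal. Each component contains at most one vertex of the form $s(u,m)=(q_0;u,m,1,m,0)$. The machine preserves the sign of $N$ and its part prime to the $p_i$, and it fixes $N=0$. Hence $s(u,m)$ is connected to a terminal vertex exactly when $m=2^n$ and $r_n=u$ for some $n$.

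Finally add the vertices $\iota(u)$, and an edge from $\iota(u)$ to $s(u,m)$ for every $(u,m)$. The result is still a forest. For each $u$ at most one $m$ leads to a terminal vertex, so (1) and (2) hold. Every name in $\Omega_u$ has $u$ as a coordinate, which gives (3).
\end{proof}

\begin{lem}\label{acyclic}
There is a finite $2$-complex $K$ with one vertex that is acyclic and aspherical, and whose fundamental group $Q$ is hyperbolic. It has an edge $\beta$ whose lifts concatenate to geodesic lines in the $1$-skeleton of $\widetilde K$.
\end{lem}

\begin{proof}
Put $w(i,j)=\prod_{k=i}^jbc^kb^{-1}c^{-k}$, and let $K$ be the complex of
\[
\langle b,c\mid w(1,N)\,c,\ \ w(N+1,2N)\,bc\rangle .
\]
The matrix of exponent sums is unimodular, so $K$ is acyclic and neither relator is a proper power. Pieces have length $O(N)$, and the relators have length at least $N^2$. For large $N$ the presentation is therefore $C'(1/12)$. So $K$ is aspherical and $Q$ is hyperbolic.

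Let $\beta$ be the edge $b$. Suppose that some power of $b$ is not geodesic. Let $v$ be a shortest word that equals some $b^n$ in $Q$ with $|v|<|n|$. Then $v$ is geodesic and does not end in $b^{\pm1}$. By Greendlinger's lemma \cite[\S V.4]{LS}, the reduced word $vb^{-n}$ contains more than three quarters of a relator. No cyclic relator contains $b^{\pm2}$, so $v$ contains more than half of a relator. This is a contradiction.
\end{proof}

We now define $X$. Start with one vertex $*$, a loop $a$ for each $a\in A$, and a loop $\ell_u$ for each $u\in F$. Attach triangles imposing $\ell_ua=\ell_{ua}$ for $(u,a)\in F\times A$, and one triangle with all three sides equal to $\ell_1$. The first family of triangles is indexed by the edges of the Cayley tree of $F$. So this complex deformation retracts to the rose on $A$. The loop $\ell_u$ is homotopic to the word $u$ across the triangles along the prefixes of $u$, which have total size $O((1+|u|)^2)$.

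Next take $K\times\Omega$, and attach a cone on $K\times\{\omega\}$ for every terminal vertex $\omega$. Add two copies of this space to our complex. Write $K_u$ and $K_u'$ for the two copies of $K\times\{\iota(u)\}$, and $\beta_u,\beta_u'$ for their distinguished edges. Identify the vertices of all the $K_u$ and $K_u'$ with $*$. Finally, for each $u\in F$ attach a triangle $\Delta_u$ imposing
\[
\ell_u\beta_u'=\beta_u .
\]

Triangulating $K$, the products and the cones in a fixed way makes $X$ an affine complex. We argue with the untriangulated cells. The vertex $*$ has weight $1$. The other cells of $K_u$, $K_u'$ and $\Delta_u$ have weight $1+|u|$. The remaining cells of $K\times\Omega$ have the weight of their $\Omega$ coordinate.

Let $X_0$ be the component of $*$, and let $\Gamma=\pi_1(X_0)$. For $u\in R$, the groups of $K_u$ and $K_u'$ are killed, and $\Delta_u$ imposes $u=1$. For $u\notin R$ they are not killed. Thus $\Gamma$ is obtained from
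\[
\Gamma_2=M*F(\beta_u':u\notin R)
\]
by amalgamating a copy of $Q$ along each of the infinite cyclic groups $\langle\beta_u'\rangle$ and $\langle u\beta_u'\rangle$, $u\notin R$. In particular $M$ and these copies of $Q$ embed in $\Gamma$.

We analyse $\widetilde X_0$ in stages. Let $X_1\subset X_0$ consist of the loops $a$ and $\ell_u$, all the triangles listed above, and all the $K_u$ and $K_u'$. Let $X_2\subset X_1$ be obtained by keeping, for $u\notin R$, only the loops $\beta_u$ and $\beta_u'$ from $K_u$ and $K_u'$. Let $X_3$ be obtained from $X_2$ by detaching from $*$, for each $u\notin R$, the common terminal vertex of $\beta_u$ and $\beta_u'$. We call the new vertices \emph{tips}. In $X_3$ the triangle $\Delta_u$ collapses onto $\ell_u$ when $u\notin R$.

Let $V$ be the cover of $X_3$ with deck group $M$, defined by killing the groups of $K_r$ and $K_r'$ for $r\in R$. These complexes lift to finite acyclic subcomplexes of $V$.

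\begin{lem}\label{core}
If $M$ has property RD, then $V$ satisfies {\rm(R)}. If the presentation is aspherical, then $V$ is acyclic. If it also satisfies a polynomial isoperimetric inequality, then $V$ satisfies {\rm(F)}.
\end{lem}

\begin{proof}
The vertices of $V$ over $*$ form a copy of $M$. Send each tip to the initial vertex of its edge $\ell_u$. The ends of an edge of weight $w$ then go to elements of $M$ at distance at most $w$. So (R) follows from Lemma \ref{centre}.

Collapse the triangles containing tips, and shrink each lift of $K_r$ and $K_r'$ to a point. This does not change homology. The result is homotopy equivalent to the universal cover of the presentation complex. This proves the second assertion.

Since $V$ is then acyclic and $2$-dimensional, only $1$-cycles need to be filled. A $1$-cycle of size at most $n$ is a sum of at most $n$ simple loops of size at most $n$. In such a loop, push each passage through a tip across its triangle $\Delta_u$. Remove each edge of $K_r$ or $K_r'$ using a fixed chain in $K$. Replace each $\ell_u$ by the word $u$. This uses a chain of polynomial size and leaves a word in $A$ of length at most $n$ that is trivial in $M$.

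Take a diagram for this word with polynomial total perimeter. A face labelled $r$ is filled in $V$ by the triangles along the prefixes of $r$, the triangle $\Delta_r$, and fixed chains in $K_r$ and $K_r'$ that bound $\beta_r$ and $\beta_r'$. This chain has size $O((1+|r|)^2)$. Adding these chains gives the required filling.
\end{proof}

The running time of the machine plays no part in this estimate, since the cones were not used.

\begin{lem}\label{layers}
If $V$ satisfies {\rm(R)} or {\rm(F)}, so does $\widetilde X$. If $V$ is acyclic, then all components of $X$ are aspherical.
\end{lem}

\begin{proof}
A tree of acyclic spaces is acyclic, so we follow acyclicity along with the other two properties.

Let $Z_2$ be a component of the preimage of $X_2$ in $\widetilde X_0$. Its stabilizer is $\Gamma_2$. It is a tree of copies of $V$, in which each tip is glued to a vertex over $*$ in another copy. Let $t$ send a vertex to the unique copy in which it is not a tip. Incident cells then have equal or adjacent values of $t$. A connected subcomplex meets each piece in a connected set, if at all. So this splitting is polynomial, and $Z_2$ inherits the properties of $V$.

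Let $Z_1$ be the preimage of $X_1$. The description of $\Gamma$ as an amalgam splits $Z_1$ into disjoint copies of $Z_2$ and copies of $\widetilde K$. They are glued along the lines that cover $\beta_u$ and $\beta_u'$, for $u\notin R$. Let $t$ send the cells of each copy of $Z_2$ to that copy. Again incident cells have equal or adjacent values of $t$.

Measure an edge path by the sum of the weights of its edges. Each line is geodesic in its copy of $\widetilde K$, by Lemma \ref{acyclic}. It is also geodesic in its copy of $Z_2$. Indeed, the cochain on $X_2$ that is $1$ on $\beta_u$ and $\beta_u'$ and zero on all other edges is a cocycle. So a path joining two points $k$ steps apart on the line contains at least $k$ edges of weight $1+|u|$.

Given a path with both ends in one piece, we may therefore replace its excursions by segments of lines, beginning with those farthest away in the tree. This does not increase its length. Hence all pieces are isometrically embedded, and the splitting is polynomial.

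The copies of $\widetilde K$ satisfy (R) uniformly because $Q$ has RD. They satisfy (F) uniformly because $Q$ is hyperbolic and, in each copy, all cells of positive dimension have the same weight. Thus $Z_1$ inherits the properties of $V$.

Finally, $\widetilde X_0$ is obtained from $Z_1$ by attaching spaces $\widehat K\times\Omega_u$ along $\widehat K\times\{\iota(u)\}$. If $u\notin R$ then $\widehat K=\widetilde K$. If $u\in R$ then $\widehat K=K$, and one fibre is coned off. Project each such space to its fibre over $\iota(u)$, sending the cone point to the vertex of $K$. By Lemma \ref{forest}(3), this takes a set of vertices of size at most $n$ to a set of size at most $Cn$ in $Z_1$. So (R) passes to $\widetilde X_0$.

Let $z$ be a cycle in a connected subcomplex $D$ of size at most $n$, with $|z|_1\le n$. Since $K$ is finite and acyclic, a fixed chain homotopy pushes $z$ off the cones. Suppose $D$ meets $Z_1$. Then in each attached space that it meets, $D$ projects to a subtree of $\Omega_u$ containing $\iota(u)$. Slide $z$ along these subtrees into $Z_1$. This uses a chain of polynomial size, and leaves a cycle of polynomial size in $Z_1$.

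If $D$ does not meet $Z_1$, it lies in a single attached space. Slide $z$ in the same way to a fibre that $D$ meets. This fibre is $K$ or $\widetilde K$ with constant weight at most $n$, so the cycle has a filling of polynomial size there. Thus (F) and acyclicity pass to $\widetilde X_0$.

Every other component of $X$ is the product of $K$ with a tree, with at most one fibre coned off. Such a component is aspherical. Projecting and sliding to a fibre gives (R) and (F) uniformly for these components, exactly as above.
\end{proof}

Since $M$ embeds in $\pi_1(X_0)$, Theorem \ref{embed} follows from Lemmas \ref{core} and \ref{layers} and Theorem \ref{reflect}. Its first part has an immediate converse, because property RD and recursive presentability both pass to finitely generated subgroups.

\begin{cor}\label{higman}
A finitely generated group embeds in a finitely presented group with property RD if and only if it is recursively presented and has property RD.
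\end{cor}

\section{Isocohomological groups containing expanders}

Fix a computable sequence of connected $d$-regular expander graphs $\Theta_n$, with girths $g_n$. We require that the integers $m_n=\lfloor g_n/100\rfloor$ are positive and strictly increasing, and that for some constant $L$,
\[
|\Theta_n|\le L^{m_n},\qquad\operatorname{diam}\Theta_n\le Lm_n .
\]
A subsequence of the Ramanujan graphs of \cite{LPS} has these properties. A \emph{labelling} orients each edge and assigns to it a letter from a finite set $A$. It is \emph{reduced} if paths without backtracking have freely reduced labels.

The next lemma is a variant of Osajda's theorem \cite{Os}. It bounds the cardinality of overlaps, as in \cite{AF}. The counting method is Rosenfeld's, in the form used by Esperet and Giocanti \cite{EG}.

\begin{lem}\label{label}
There is a computable reduced labelling of $\bigsqcup\Theta_n$ by a finite set, such that a subtree of $\Theta_n$ with $m_n$ edges has no label-preserving map to $\bigsqcup\Theta_j$ other than its inclusion.
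\end{lem}

\begin{proof}
Colour the vertices with $d^2+1$ colours so that distinct vertices within distance two have different colours. Orient each edge towards the larger colour. Put $\alpha=2d^2L$, with $L$ an integer. The label of an edge will consist of the colours of its ends and a number in $\{1,\dots,2\alpha\}$. Any such labelling is reduced. A colour-preserving map of a connected graph is determined by the image of one vertex.

We number the graphs in turn. At stage $n$ we forbid every label-preserving isomorphism, other than an identity, between a subtree of $\Theta_n$ and a subtree of $\Theta_j$ with $m_j$ edges, for $j\le n$. This suffices, because a colour-preserving map from a tree with at most $m_j$ edges to $\Theta_j$ is injective.

For a set $E$ of edges of $\Theta_n$, let $c(E)$ count the numberings of $E$ that create no forbidden isomorphism among the edges numbered so far. We show by induction on $|E|$ that
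\[
c(E)\ge\alpha\,c(E\setminus e)\qquad(e\in E).
\]
There are $2\alpha\,c(E\setminus e)$ extensions to $e$ of the admissible numberings of $E\setminus e$. A bad extension has a forbidden isomorphism $\psi:S\to S'$. After inverting $\psi$ if necessary, $e\in S\subset E$, and $S'\subset\Theta_j$ has $m_j$ edges. For given $j$ there are at most $d^{2m_j}$ choices of $S$, and at most $L^{m_j}$ choices of $\psi$.

Given $S$ and $\psi$, the numbers on $S$ are determined by those outside $S$. This is clear if $j<n$. If $j=n$, it is enough to show that no edge is periodic under $\psi$, since then the iterates of every edge eventually leave $S$. Suppose there are periodic edges. They span the same subtree in $S$ as in $S'$, because $2m_n<g_n$. This subtree is invariant, so $\psi$ fixes a vertex or reverses an edge. The colouring excludes the second possibility, and in the first it forces $\psi$ to be the identity.

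By induction $c(E\setminus S)\le\alpha^{1-m_j}c(E\setminus e)$. So the number of bad extensions is at most
\[
c(E\setminus e)\sum_{j\le n}(d^2L)^{m_j}\alpha^{1-m_j}\le\alpha\,c(E\setminus e).
\]
This completes the induction. An admissible numbering of $\Theta_n$ therefore exists, whatever the earlier choices were, and it can be found by exhaustive search.
\end{proof}

Choose a breadth-first spanning tree in each $\Theta_n$. Let $R$ be the set of labels of the fundamental cycles, and put $M=\langle A\mid R\rangle$. The set $R$ is recursively enumerable. The labelling satisfies the graphical $C'(1/100)$ condition, so we can use the following facts.

\begin{enumerate}
\item[(a)] The presentation is aspherical \cite[Theorem 2.18]{Gru}.
\item[(b)] Every label-preserving map from $\Theta_n$ to the Cayley graph of $M$ is an isometric embedding with convex image \cite[Lemma 2.15]{GS}.
\item[(c)] Every word that is trivial in $M$ bounds a diagram whose faces are labelled by simple cycles of the $\Theta_n$ and whose interior arcs are pieces \cite[Lemma 2.4]{GS}. In our case, an interior arc of a face coming from $\Theta_n$ has fewer than $m_n$ edges.
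\end{enumerate}

The proof of Greendlinger's lemma \cite[\S V.4]{LS} applies to the diagrams in (c). It shows that a nonempty cyclically reduced word $w$ that is trivial in $M$ contains, cyclically, more than half of the label of a simple cycle. Hence $w$ is a product of at most $|w|$ conjugates of labels of simple cycles, each cycle having length at most $2|w|$. The label of a simple cycle of length $l$ in $\Theta_n$ is a product of at most $l$ conjugates of elements of $R^{\pm1}$. Each of these elements has length at most $2Lm_n+1\le Cl$. Therefore \emph{the presentation satisfies a polynomial isoperimetric inequality.}

\begin{lem}\label{monster}
The group $M$ has property RD.
\end{lem}

\begin{proof}
A \emph{copy} is a label-preserving map from some $\Theta_n$ to the Cayley graph. We identify it with its image. The group $M$ acts freely and transitively on the copies of each $\Theta_n$. By (b), the intersection of two copies is connected. By Lemma \ref{label}, a copy of $\Theta_n$ therefore shares at most $m_n$ vertices with any other copy.

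Choose a geodesic $[x,y]$ for each ordered pair in $M$, equivariantly. A copy of $\Theta_n$ is \emph{long} on $[x,y]$ if it contains at least $m_n$ of its edges. These edges are consecutive by convexity, and any $m_n$ consecutive ones determine the copy.

Fix $r\ge1$, and let $E'$ be the set of all vertices and all copies. If $d(x,y)\le r$, let $\kappa(x,y)\subset E'$ consist of the vertices of $[x,y]$, the copies long on $[x,y]$, and the vertices lying in two different such copies. Otherwise let it be empty. There are at most $r^2$ long copies, so $|\kappa(x,y)|\le r+1+r^2+r^5$.

Let $\cS'$ consist of the constant triples in $E'$ and the cyclic permutations of the triples $(v',v,\Theta)$, where $\Theta$ is a copy of some $\Theta_n$ with $m_n\le r$ and $v,v'\in\Theta$. We check the hypothesis of Lemma \ref{centre} for the triples $(x,y,z)$ of diameter at most $r$. Take a diagram $D$ as in (c) for the triangle with sides $[x,y]$, $[y,z]$, $[z,x]$. By (b), its faces are embedded and each maps into a copy.

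\emph{Every face has at most nine interior arcs.} Consider a disc component of $D$ with at least two faces. Its boundary is a union of at most three geodesics. Let $e(\Pi)$ and $i(\Pi)$ count the maximal exterior and interior arcs of a face $\Pi$. Euler's formula gives
\[
\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)\ge6 .
\]
A face with $e\ge2$ has $i\ge2$, and a face with $e=0$ has $i>100$. A face with $e=1$ whose exterior arc is geodesic has $i>50$. At most three faces remain, and each contributes at most $3$. So every term is at least $-3$, which proves the assertion.

A side of the triangle contains at most half of the edges of a face $\Pi$, since it is geodesic. The interior arcs account for less than $9/100$ of them. Hence two of the sides each contain at least a fifth of the edges of $\Pi$, and the copy containing $\Pi$ is long on both.

If some copy is long on all three sides, it gives a constant triple as required. Assume that none is. Name each face after the corner shared by the two sides on which its copy is long. An edge that lies in no face lies on two sides, and we name it after their common corner. Name each corner after itself. Call all of these \emph{cells}.

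A vertex lying in both a $y$-cell and a $z$-cell belongs to $\kappa(y,z)$. Indeed, either it lies on $[y,z]$, or it lies in two different copies that are long on $[y,z]$. The same holds for the other two sides.

Suppose that every edge of every side lies in a cell named after an endpoint of that side. Since $D$ is contractible, there is a map from a $2$-simplex to $D$ taking sides to sides and corners to corners. By the Knaster--Kuratowski--Mazurkiewicz lemma, some vertex lies in cells of all three names. This vertex gives a constant triple as required.

Otherwise we may assume that a $z$-face $\Pi$ has an edge on $[x,y]$. Let $\Theta$ be its copy. Let $v$ be the end nearer $y$ of the last such edge, and $v'$ the end nearer $x$ of the first. We claim that $v$ lies in a $y$-cell. If $v\ne y$, the next edge of $[x,y]$ lies in a cell $\Pi'\ne\Pi$. If $\Pi'$ were an $x$-cell or a $z$-cell, it would also have an edge on $[z,x]$. But $\Pi$ has an edge on $[y,z]$. The boundary edges of $\Pi$ and $\Pi'$ would then interlace, contradicting planarity. This proves the claim.

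Thus $v\in \kappa(x,y)\cap \kappa(y,z)$, and symmetrically $v'\in \kappa(x,y)\cap \kappa(z,x)$. Also $\Theta\in \kappa(y,z)\cap \kappa(z,x)$. So $(v',v,\Theta)$ is the required triple.

It remains to bound $\|\cS'\|$. The constant triples have norm at most $1$. Fix a copy $\Theta$ of $\Theta_n$, and write $g(v)=g(v,\Theta)$ and $h(v')=h(\Theta,v')$. Extend these functions by zero outside $\Theta$. Then
\[
\sum_{v,v'\in\Theta}f(v',v)g(v)h(v')=\sum_{\gamma\in M}f(1,\gamma)k(\gamma),
\qquad k(\gamma)=\sum_{v'}g(v'\gamma)h(v'),
\]
and
\[
\sum_\gamma k(\gamma)^2=\sum_{\delta\in M}\Big(\sum_vg(v)g(\delta v)\Big)\Big(\sum_{v'}h(v')h(\delta v')\Big).
\]
The term $\delta=1$ is at most $\|g\|^2\|h\|^2$. For $\delta\ne1$ the inner sums run over $\Theta\cap\delta^{-1}\Theta$, which has at most $m_n$ vertices. Hence
\[
\sum_{\delta\ne1}\Big(\sum_vg(v)g(\delta v)\Big)^2\le m_n\sum_{\delta,v}g(v)^2g(\delta v)^2\le m_n\|g\|^4,
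\]
and likewise for $h$. By Cauchy--Schwarz, $\|k\|_2^2\le(1+m_n)\|g\|^2\|h\|^2$. There are at most $r$ values of $n$ with $m_n\le r$, so $\|\cS'\|\le1+3r\sqrt{1+r}$. Lemma \ref{centre} now gives property RD.
\end{proof}

\begin{thm}\label{main}
There is a group $G$ with a finite classifying space, property RD, and polynomially bounded Dehn functions in every dimension, which coarsely contains a sequence of expanders. In particular, $G$ is isocohomological and satisfies the hypotheses of Connes and Moscovici, but it does not embed coarsely in Hilbert space.
\end{thm}

\begin{proof}
We have shown that $M$ satisfies all the hypotheses of Theorem \ref{embed}. So it embeds in a group $G\in\cC$, and $G$ is isocohomological. The graphs $\Theta_n$ embed isometrically in $M$, by (b). The inclusion of a finitely generated subgroup is a coarse embedding. Expanders admit no coarse embeddings in Hilbert space with common control functions, so $G$ admits none.
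\end{proof}

Thus $G$ satisfies the strong Novikov conjecture by \cite{CM}, although it has infinite asymptotic dimension and does not have property A. The same phenomenon occurs for manifolds.

\begin{cor}
There is a closed aspherical manifold whose fundamental group has all the properties in Theorem \ref{main}.
\end{cor}

\begin{proof}
Thicken a finite classifying space of $G$ to a compact manifold $N$. Give $\partial N$ a flag triangulation with vertex set $J$. For $I\subset J$, let $H_I$ be the right-angled Coxeter group generated by the lifts to $\widetilde N$ of the vertices in $I$, where adjacent lifts commute. Put $G_I=H_I\rtimes G$, and let $\pi_I$ be the kernel of the natural map $G_I\to(\Z/2)^I$. By Davis's reflection trick \cite[\S11.1]{Da}, $\pi_J$ is the fundamental group of a closed aspherical manifold. It contains $G$, so it suffices to show that $\pi_I\in\cC$ for all $I$.

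We have $\pi_\emptyset=G$. For $v\in I$, the lifts of $v$ are pairwise nonadjacent, and $G$ permutes them freely and transitively. Therefore
\[
G_I=G_{I\setminus v}*_H(H\times\Z/2),
\]
where $H\le H_{I\setminus v}$ is generated by the finitely many neighbours of one lift of $v$. The subgroup $G_{I\setminus v}$ is a retract. The subgroup $H$ is undistorted, because an element of $H_I$ of length $n$ in $G_I$ is a product of at most $n$ Coxeter generators, and $H$ is a retract of $H_I$.

So $\pi_I$ splits as a finite graph of groups with undistorted vertex and edge groups. Each of these is isomorphic to $\pi_{I\setminus v}$ or to the commutator subgroup of $H$. The latter is in $\cC$ by the same induction, applied to a finitely generated right-angled Coxeter group with $G$ trivial. Corollary \ref{graphs} completes the induction.
\end{proof}

We close with a remark on the scope of these results. The fillings in Theorem \ref{main} are integral chains, which is what polynomial cohomology requires. A disc bounding a relator of $M$ is obtained here only by following the computation that produced the relator. We therefore make no claim that the classical Dehn function of $G$ is polynomially bounded, or that $G$ is combable. In particular, the theorem does not decide whether automatic or quasigeodesically combable groups embed coarsely in Hilbert space \cite[\S1.2]{En}.

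\end{document}
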